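\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{question}{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sol}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathbf i}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tends}{\rightsquigarrow}
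\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Derivation of the Calogero--Moser derivative NLS\\ through Dunkl operators at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Calogero--Moser derivative nonlinear Schr\"odinger equation on the circle governs the dynamics of $N$ quantum Calogero--Sutherland particles when $N\to\infty$ and the coupling $\theta$ satisfies $\theta N\to\ga>-1$. This equation had been obtained from the particle system only by formal arguments. We show that a Bose--Einstein condensate with an arbitrary $H^1$ profile persists for all times and that its profile solves the equation. The inverse-square interaction is not regularized. The result covers the defocusing equation at every mass and the focusing equation at every subcritical mass. The proof rests on an equivalence between condensation and a Law of Large Numbers for one Dunkl operator, whose limit is the Lax operator of the equation.
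\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

This paper connects two subjects. The first is the continuum description of particles with inverse-square interaction, known on the circle as the Calogero--Sutherland model \cite{Su}. Hydrodynamic equations for the quantum model were proposed on the basis of collective field theory, see \cite{AJL,AW}. Abanov, Bettelheim and Wiegmann \cite{ABW}, working with the classical model, rewrote these equations as a single nonlinear Schr\"odinger equation; see also \cite{SAX}. Its defocusing version had appeared in the theory of internal waves \cite{Pe}. Under the name \emph{Calogero--Moser derivative NLS}, the equation has been studied intensively since the work of G\'erard and Lenzmann \cite{GL}. We mention well-posedness in the scaling-critical space \cite{Ba,KLV}, the theory for data with frequencies of both signs \cite{CFL1,CFL2}, and finite-time blow-up \cite{CL}. However, the passage from the particles to the equation has remained formal. The rigorous links known to us go the other way: they recover finitely many classical particles from multi-soliton solutions \cite{GL,Wa}.

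The second subject is the high-temperature regime of random matrix $\beta$--ensembles, in which $\theta=\beta/2$ tends to $0$ and $\theta N\to\ga$. Benaych-Georges, Cuenca and Gorin \cite{BCG} found that in this regime a Dunkl operator in $N$ variables acts on an almost factorized function as an operator in \emph{one} variable. Each of its $N-1$ exchange terms is small, and their sum has a deterministic limit. They deduced that a Bessel generating function factorizes asymptotically if and only if the underlying particles obey a Law of Large Numbers. A discrete version is developed in \cite{CD}.

We carry this idea from Taylor coefficients of generating functions over to wave functions in a Hilbert space, where asymptotic factorization is Bose--Einstein condensation. The outcome is as follows.
\begin{itemize}
\item States of bounded energy per particle condense if and only if they satisfy a Law of Large Numbers for the Dunkl operator, see Theorem \ref{thm_LLN}.
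\item Condensation is preserved by the Calogero--Sutherland dynamics for all times, and the condensate solves the Calogero--Moser derivative NLS, see Theorem \ref{thm_main}. To our knowledge, this is the first rigorous derivation of this equation from a many-body system.
\item The empirical measure of the particles at time $t$ has a deterministic limit, with explicit Fourier coefficients, see Corollary \ref{cor_density}.
\end{itemize}

\subsection{Calogero--Sutherland dynamics as $\theta N\to\ga$}

Let $\T=\R/2\pi\mathbb Z$. Integrals over $\T$ are taken against the Lebesgue measure of total mass $1$. We write $D=-\ii\pa_x$. The Calogero--Sutherland Hamiltonian is the operator
\begin{equation}\label{eq_HN}
H_N=-\sum_{i=1}^N\frac{\pa^2}{\pa x_i^2}+\sum_{i<j}\frac{\theta(\theta-1)}{2\sin^2\frac{x_i-x_j}{2}}
\end{equation}
on symmetric functions in $L^2(\T^N)$. We use its standard realization, in which wave functions behave like $|x_i-x_j|^\theta$ at collisions. Namely, set
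$$
W_N(x_1,\dots,x_N)=\prod_{i<j}\bigl|e^{\ii x_i}-e^{\ii x_j}\bigr|^{2\theta}.
$$
This is the weight of the circular $\beta$--ensemble, and the words ``high temperature'' refer to it. It is integrable exactly when $\theta>-1/N$. For such $\theta$, we let $H_N$ be the closure of \eqref{eq_HN} from the functions $W_N^{1/2}\Phi$, where $\Phi$ is a symmetric trigonometric polynomial. It is self-adjoint, see Section \ref{sec_ops}.

Throughout the paper $\theta$ depends on $N$, and all limits in $N$ are taken in the regime
\begin{equation}\label{eq_regime}
N\to\infty,\qquad \ga_N:=\theta N\to\ga\in(-1,\infty).
\end{equation}
The reason for this choice is simple. Collective field theory assigns to a probability density $\rho$ and a momentum field $v$ the energy per particle
$$
\int\rho\,\Bigl[v^2+\tfrac14\bigl((1-\theta)\rho'/\rho-\theta N\,\mathsf H\rho\bigr)^2\Bigr],
$$
where $\mathsf H$ is the Hilbert transform. The dispersive term $\rho'/\rho$ and the interaction are of the same order as $N\to\infty$ only if $\theta$ is of order $1/N$. The predicted evolution, written for a function $u$ with $|u|^2=\rho$ and $(\arg u)'=v$, is then
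\begin{equation}\label{eq_NLS}
\ii\,\pa_tu=-\pa_x^2u+\ga\,\bigl(|D|\,|u|^2\bigr)\,u+\frac{\ga^2}{4}|u|^4u,\qquad \|u\|_{L^2}=1.
\end{equation}
This is the Calogero--Moser derivative NLS in its canonical Hamiltonian form, as in \cite{ABW,GL}. The gauge transformation $q=u\exp\bigl(-\frac{\ii\ga}{2}\pa_x^{-1}(|u|^2-1)\bigr)$ turns it into the other familiar form $\ii q_t+q_{xx}=\ga\, q\,(D+|D|)|q|^2$, up to a time-dependent translation and phase. The equation is defocusing for $\ga>0$ and focusing for $\ga<0$. The number $|\ga|$ is the mass measured in units of the critical mass.

By a \emph{solution} of \eqref{eq_NLS} we mean a locally bounded map $t\mapsto u_t$ from $\R$ to $H^1(\T)$ which is continuous in $L^2(\T)$ and satisfies \eqref{eq_NLS} in the sense of distributions. From now on a subscript $t$ denotes the value at time $t$.

\begin{question}
Does \eqref{eq_NLS} describe the evolution $e^{-\ii tH_N}$ as $N\to\infty$?
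\end{question}

For a symmetric unit vector $\Psi\in L^2(\T^N)$, let $\Gamma^{(k)}_\Psi$ be its $k$--particle density matrix, that is, the partial trace of $|\Psi\ra\la\Psi|$ over $N-k$ variables.

\begin{df}
A sequence of symmetric unit vectors $\Psi_N\in L^2(\T^N)$ \emph{condenses to} a unit vector $u\in L^2(\T)$ if $\la u,\Gamma^{(1)}_{\Psi_N}u\ra\to1$. It has \emph{bounded energy} if $\la\Psi_N,H_N\Psi_N\ra\le CN$, in the sense of quadratic forms, for some constant $C$.
\end{df}

Condensation implies that $\Gamma^{(k)}_{\Psi_N}\to|u^{\otimes k}\ra\la u^{\otimes k}|$ in trace norm for each $k$, because $1-\la u^{\otimes k},\Gamma^{(k)}u^{\otimes k}\ra\le k\,(1-\la u,\Gamma^{(1)}u\ra)$.

\begin{thm}\label{thm_main}
Let $\ga>-1$ and let $u_0\in H^1(\T)$ satisfy $\|u_0\|_{L^2}=1$. Then \eqref{eq_NLS} has exactly one solution $u_t$ with initial value $u_0$. Suppose that either
\begin{enumerate}
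\item[(a)] $\Psi_N$ has bounded energy and condenses to $u_0$, or
\item[(b)] $\Psi_N=u_0^{\otimes N}$.
\end{enumerate}
Set $\Psi_N(t)=e^{-\ii tH_N}\Psi_N$. Then in the regime \eqref{eq_regime}, for all $k\ge1$ and $t_0>0$,
$$
\sup_{|t|\le t_0}\ \Tr\Bigl|\Gamma^{(k)}_{\Psi_N(t)}-|u_t^{\otimes k}\ra\la u_t^{\otimes k}|\Bigr|\longrightarrow0.
$$
\end{thm}

The theorem is proven in Section \ref{sec_app}. The function $u_0$ may have zeros, and it need not belong to the Hardy space.

\begin{remark}
The general theory of mean-field limits, see for instance \cite{AGT,ESY,KP}, does not apply to \eqref{eq_HN}. The pair potential is not locally integrable, and already the ground state has infinite kinetic energy when $0<|\theta|<1/N$. The usual Hartree ansatz even gives a wrong answer: the finite part of the potential produces the cubic term of \eqref{eq_NLS}, but misses the quintic one. The closest results known to us concern almost-bosonic anyons in the plane \cite{GiL,GPA}, where the singular interaction is smeared over a small radius.
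\end{remark}

\begin{remark}
For $\ga<-1$ the weight $W_N$ is not integrable and the above definition of $H_N$ breaks down. The focusing equation can also blow up in finite time \cite{CL}. We do not treat the endpoint $\ga=-1$, the model on the real line, or classical particles, and we obtain no rate of convergence.
\end{remark}

\subsection{Condensation through a Law of Large Numbers}

We single out the first particle and consider three operators: multiplication $Z$ by $e^{\ii x_1}$, the Dunkl operator $T$ in the variable $x_1$, and the symmetrization $P$. Theorem \ref{thm_LLN} says that for states of bounded energy the following are equivalent.
\begin{enumerate}
\item The states condense to $u$.
\item The joint moments of $Z$, $T$, $P$ converge to the joint moments, in the state $u$, of
$$
e^{\ii x},\qquad L_u=D+\tfrac\ga2\,u\,\sgn(D)\,\bar u,\qquad |u\ra\la u|.
$$
\end{enumerate}
The second property is easy to follow in time. The operators $T$ and $P$ are conserved, and $Z$ evolves by a closed formula. The same formula holds along solutions of \eqref{eq_NLS}. Thus Theorem \ref{thm_main} follows by using the equivalence twice, from 1 to 2 at time $0$ and from 2 to 1 at time $t$.

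This scheme, and the replacement of $T$ by an operator in one variable, are taken from \cite{BCG}, where the equivalence is applied first to two summands and then to their sum. Our $L_u$ plays the role of the operator $\pa+\ga d+*_g$ of that paper. The analysis is different. In \cite{BCG} one manipulates finitely many Taylor coefficients, whereas we have to control the singular exchange terms in $L^2$, knowing only the energy. Also, the converse implication there comes from a triangular linear system. Here we use the Law of Large Numbers to build an auxiliary vector which, in a weak sense, does not depend on $x_1$.

\subsection{Connection to Lax pairs and explicit formulas}

Up to the gauge transformation, $L_u$ is the Lax operator found in \cite{GL} on the Hardy space; a Lax pair without that restriction appears in \cite{CFL1}. Theorem \ref{thm_words} below is a version of the explicit formulas of \cite{Ba,KLV}, whose idea goes back to G\'erard \cite{Ge}. We prove it, and the existence of solutions, because we need them for all $H^1$ solutions in our gauge. We make no claim of novelty for the well-posedness of \eqref{eq_NLS}, for which see \cite{CFL2}.

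On the side of the particles, the use of Dunkl operators as Lax operators is classical \cite{Po,BGHP}. Their relation to the Benjamin--Ono Lax operator in infinitely many variables is explained in \cite{NS,SV}. An exact transport equation for the quantum Calogero model was recently given in \cite{BE}.

\section{Dunkl operators and their limit}

Inner products are linear in the second argument. The letter $C$ denotes constants independent of $N$, and estimates are claimed for large $N$.

\subsection{Operators in $N$ variables}\label{sec_ops}

Put $\sigma(x)=\ii\cot(x/2)$, $\pa_i=\pa/\pa x_i$ and $D_i=-\ii\pa_i$. Let $s_{ij}$ exchange $x_i$ and $x_j$. The trigonometric Dunkl operators of Heckman \cite{He} are
\begin{equation}\label{eq_Dunkl}
T_i=D_i-\frac\theta2\sum_{j\ne i}\sigma(x_i-x_j)(1-s_{ij}),
\end{equation}
and the Heckman--Opdam Laplacian is
\begin{equation}\label{eq_Laplacian}
\HH=\sum_{i}D_i^2-\theta\sum_{i<j}\left[\cot\tfrac{x_i-x_j}2\,(\pa_i-\pa_j)-\frac{1-s_{ij}}{2\sin^2\frac{x_i-x_j}2}\right].
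\end{equation}
They act continuously on $C^\infty(\T^N)$. For each $n$ they preserve the finite-dimensional space of trigonometric polynomials with all exponents in $[-n,n]$. We use the following known facts.

\begin{thm}[\cite{Ch,Op}; see also \cite{Sc} for the formula \eqref{eq_Laplacian}]\label{thm_known}
Let $\theta\ge0$. On trigonometric polynomials, the Cherednik operators $\xi_i=T_i+\frac\theta2\sum_{j\ne i}\sgn(i-j)s_{ij}$ commute with each other and are symmetric in $L^2(\T^N,W_N)$. They satisfy $\sum_i\xi_i^2=\HH+E_N$, where $E_N=\theta^2N(N^2-1)/12$.
\end{thm}

For fixed trigonometric polynomials these assertions are identities between functions of $\theta$ analytic in $\Re\theta>-1/N$. Hence they hold for all $\theta>-1/N$. The operator $\HH$ commutes with the $\xi_i$ and, by \eqref{eq_Laplacian}, with permutations. Therefore it commutes with the $T_i$.

Let $\K_N\subset L^2(\T^N,W_N)$ be the subspace of functions symmetric in $x_2,\dots,x_N$. On $\K_N$ we consider $\HH$ and
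$$
Z=e^{\ii x_1},\qquad T=T_1,\qquad P=\frac1N\Bigl(1+\sum_{j\ge2}s_{1j}\Bigr).
$$
Here $P$ is the orthogonal projection onto fully symmetric functions. For $a,b\in\R$, the operators $aT+bP$ and $\HH$ are symmetric and commute on an exhausting family of finite-dimensional invariant subspaces. Thus their closures are commuting self-adjoint operators. Their domains contain the smooth functions in $\K_N$.

On symmetric trigonometric polynomials one has $W_N^{-1/2}H_NW_N^{1/2}=\HH+E_N$, see \cite{Su}. In particular, $H_N$ is self-adjoint. We always write
$$
\Psi_N=W_N^{1/2}\Phi_N,\qquad \Phi_N\in\K_N,
$$
so that $\Phi_N$ evolves by $e^{-\ii t\HH}$, up to a phase. For smooth symmetric $\Phi$ one has $\HH\Phi=\sum_iT_i^2\Phi$ and $T_i\Phi=D_i\Phi$. Hence
\begin{equation}\label{eq_energyN}
\la\Psi_N,H_N\Psi_N\ra=N\|\pa_1\Phi_N\|^2+E_N\|\Phi_N\|^2,\qquad 0\le E_N\le CN.
\end{equation}

\begin{prop}\label{prop_Heis}
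Let $\Lambda_N=2T+\ga_NP+1-\theta$. Then $e^{\ii t\HH}Ze^{-\ii t\HH}=Ze^{\ii t\Lambda_N}$ on $\K_N$.
\end{prop}
\begin{proof}
With $r=x_1-x_j$ we have $Z^{-1}s_{1j}Z=e^{-\ii r}s_{1j}$ and $\frac{1-e^{-\ii r}}{2\sin^2(r/2)}=1+\sigma(r)$. Hence, on trigonometric polynomials in $\K_N$,
$$
Z^{-1}\HH Z-\HH=2D_1+1-\theta\sum_{j\ge2}\sigma(x_1-x_j)+\theta\sum_{j\ge2}\bigl(1+\sigma(x_1-x_j)\bigr)s_{1j}=2T+1+\theta(NP-1).
$$
The right-hand side is $\Lambda_N$, which commutes with $\HH$. So $Z^{-1}e^{\ii t\HH}Z=e^{\ii t\Lambda_N}e^{\ii t\HH}$.
\end{proof}

\subsection{Operators in one variable}

Let $S=\sgn(D)$, with $\sgn 0=0$. This is the principal value convolution with $\sigma$. For a unit vector $u\in L^2(\T)$ which belongs to $H^1(\T)$, define
$$
Zf=e^{\ii x}f,\qquad L_uf=Df+\tfrac\ga2\,u\,S(\bar uf),\qquad P_uf=\la u,f\ra u.
$$
Since $u$ is bounded, $L_u$ is self-adjoint with domain $H^1(\T)$ and has compact resolvent.

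\begin{lemma}\label{lem_irred}
A nonzero closed subspace of $L^2(\T)$ which is invariant under $Z^{\pm1}$ and $(L_u\pm\ii)^{-1}$ is the whole space.
\end{lemma}
\begin{proof}
The orthogonal projection onto the subspace commutes with $Z$, so it is multiplication by an indicator function $\mathbf 1_E$. It commutes with the resolvent of $L_u$, so it preserves $H^1$. Thus $\mathbf 1_E\in H^1$, which forces $\mathbf 1_E$ to be constant.
\end{proof}

\subsection{Limits in varying Hilbert spaces}\label{sec_conv}

We recall a notion of convergence going back to \cite{Tr}, see also \cite{KS}. An \emph{embedding} is a sequence of linear maps $\iota_N$ from a dense subspace of $L^2(\T)$ to $\K_N$ such that $\|\iota_Ng\|\to\|g\|$ for every $g$ in this subspace. For $F_N\in\K_N$ and $f\in L^2(\T)$, we write $F_N\tends f$ if for each $\eps>0$ there is $g$ with $\|f-g\|<\eps$ and $\limsup\|F_N-\iota_Ng\|<\eps$.

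Every $f$ is the limit of some sequence, by a diagonal argument. Linear combinations and inner products pass to the limit. If $F_N^n\tends f^n$, $f^n\to f$, and $\lim_n\limsup_N\|F_N-F_N^n\|=0$, then $F_N\tends f$.

For uniformly bounded operators $A_N$ on $\K_N$ and a bounded operator $A$ on $L^2(\T)$, we write $A_N\tends A$ if $F_N\tends f$ implies $A_NF_N\tends Af$. It suffices to check this for $f$ in a dense set and for one sequence $F_N\tends f$. Convergence of operators is preserved by sums, products, and norm limits which are uniform in $N$.

\begin{lemma}\label{lem_TK}
Let $A_N$ and $A$ be self-adjoint. The following are equivalent.
\begin{enumerate}
\item[(i)] For each $f$ in some core of $A$ there are $F_N$ in the domain of $A_N$ with $F_N\tends f$ and $A_NF_N\tends Af$.
\item[(ii)] The same holds for each $f$ in the domain of $A$.
\item[(iii)] $(A_N\pm\ii)^{-1}\tends(A\pm\ii)^{-1}$.
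\item[(iv)] $\psi_N(A_N)\tends\psi(A)$ whenever the functions $\psi_N$ are continuous, uniformly bounded, and converge to $\psi$ locally uniformly on $\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under (i) we have $(A_N\pm\ii)F_N\tends(A\pm\ii)f$, and the vectors on the right are dense. This gives (iii). Under (iii), choose $G_N\tends(A+\ii)f$ and set $F_N=(A_N+\ii)^{-1}G_N$. This gives (ii), hence (i).

By the Stone--Weierstrass theorem, (iii) implies $\psi(A_N)\tends\psi(A)$ for continuous $\psi$ vanishing at infinity. To get (iv), test on the sequences $\zeta(A_N)G_N\tends\zeta(A)g$, where $\zeta$ is continuous with compact support, and note that $\psi_N\zeta\to\psi\zeta$ uniformly. Finally, (iv) contains (iii).
\end{proof}

\section{Statements of the Main Results}

\subsection{Law of Large Numbers for wave functions}

A \emph{word} is a finite product of the symbols $Z$, $Z^{-1}$ and $\psi(aT+bP)$, where $a,b\in\R$ and $\psi$ is a bounded continuous function on $\R$. In particular, $P$ is a word. Let $\mathcal A$ be the $*$--algebra of formal linear combinations of words. An element $A\in\mathcal A$ defines an operator $A^N$ on $\K_N$, whose norm is bounded uniformly in $N$. Substituting $(Z,L_u,P_u)$ for $(Z,T,P)$, it also defines an operator $A^u$ on $L^2(\T)$.

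\begin{df}
A sequence $\Psi_N=W_N^{1/2}\Phi_N$ of symmetric unit vectors \emph{satisfies the LLN with profile $u$} if
$$
\la\Phi_N,A^N\Phi_N\ra\to\la u,A^uu\ra\qquad\text{for all }A\in\mathcal A.
$$
\end{df}

\begin{thm}[Condensation and the Law of Large Numbers]\label{thm_LLN}
Let $u\in H^1(\T)$ satisfy $\|u\|_{L^2}=1$, and let $\Psi_N$ have bounded energy. In the regime \eqref{eq_regime}, the sequence $\Psi_N$ condenses to $u$ if and only if it satisfies the LLN with profile $u$.
\end{thm}

Section \ref{sec_LLN} contains the proof. The LLN is used in the following form.

\begin{lemma}\label{lem_embed}
If $\Psi_N$ satisfies the LLN with profile $u$, then there is an embedding for which $\Phi_N\tends u$ and $A^N\tends A^u$ for all $A\in\mathcal A$.
\end{lemma}
\begin{proof}
The vectors $A^uu$, $A\in\mathcal A$, form a dense subspace by Lemma \ref{lem_irred}. Choose an algebraic basis $A_\alpha^uu$ of this subspace and set $\iota_N(A_\alpha^uu)=A_\alpha^N\Phi_N$. The LLN for $A^*A$ says that $\|A^N\Phi_N\|\to\|A^uu\|$ for every $A$. It follows that $\iota_N$ is an embedding and that $\|\iota_N(A^uu)-A^N\Phi_N\|\to0$. So $A^N\Phi_N\tends A^uu$ for all $A$. Applying this to products $AB$ gives $A^N\tends A^u$.
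\end{proof}

\subsection{Evolution of words under the equation}

Write $\Lambda=2T+\ga P+1$, so that $e^{\ii t\Lambda}$ is a word. Let $\tau_t:\mathcal A\to\mathcal A$ be the substitution
$$
Z\mapsto Ze^{\ii t\Lambda},\qquad Z^{-1}\mapsto e^{-\ii t\Lambda}Z^{-1},\qquad \psi(aT+bP)\mapsto\psi(aT+bP).
$$

\begin{thm}\label{thm_words}
For every solution $u_t$ of \eqref{eq_NLS}, every $t\in\R$ and every $A\in\mathcal A$,
$$
\la u_t,A^{u_t}u_t\ra=\la u_0,(\tau_tA)^{u_0}u_0\ra.
$$
\end{thm}

This counterpart of Proposition \ref{prop_Heis} is proven in Section \ref{sec_words}.

\section{Applications}\label{sec_app}

Here we deduce Theorem \ref{thm_main} from Theorems \ref{thm_LLN} and \ref{thm_words}. A solution with initial value $u_0$ exists by Proposition \ref{prop_exist}. Until Section \ref{sec_unique}, $u_t$ denotes any such solution.

\subsection{States of bounded energy}

\begin{proof}[Proof of Theorem \ref{thm_main} in case (a)]
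By Theorem \ref{thm_LLN}, $\Psi_N$ satisfies the LLN with profile $u_0$. Take the embedding of Lemma \ref{lem_embed} and any convergent sequence $t_N\to t$. By Duhamel's formula,
$$
\bigl\|e^{\ii t_N\Lambda_N}-e^{\ii t_N(2T+\ga P+1)}\bigr\|\le|t_N|\bigl(|\ga_N-\ga|+|\theta|\bigr)\to0.
$$
Lemma \ref{lem_TK} therefore gives $e^{\pm\ii t_N\Lambda_N}\tends(e^{\pm\ii t\Lambda})^{u_0}$. The operators $\psi(aT+bP)$ commute with $e^{\ii t_N\HH}$. Together with Proposition \ref{prop_Heis}, this shows that
$$
e^{\ii t_N\HH}A^Ne^{-\ii t_N\HH}\tends(\tau_tA)^{u_0},\qquad A\in\mathcal A.
$$
We take expectations in $\Phi_N\tends u_0$ and use Theorem \ref{thm_words}. It follows that $\Psi_N(t_N)$ satisfies the LLN with profile $u_t$. The energy is conserved, so by Theorem \ref{thm_LLN} the sequence $\Psi_N(t_N)$ condenses to $u_t$. Since $t_N$ was arbitrary and $u_t$ is continuous in $L^2$, the convergence is uniform on bounded time intervals.
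\end{proof}

\subsection{Product states}

A product state has infinite energy in general. Since the evolution is unitary, case (b) follows from case (a) and the next statement.

\begin{prop}
Let $u\in H^1(\T)$ satisfy $\|u\|_{L^2}=1$. There is a sequence $\Psi_N$ of bounded energy with $\|\Psi_N-u^{\otimes N}\|\to0$.
\end{prop}
\begin{proof}
We correct $u^{\otimes N}$ by a Jastrow factor of range $1/N$. Put
$$
v(x)=\max\Bigl(0,\ \log\frac{1}{N|1-e^{\ii x}|}\Bigr),\qquad V=\sum_{i<j}v(x_i-x_j),\qquad J=e^{-\theta V},
$$
and $\Psi_N=Ju^{\otimes N}/\|Ju^{\otimes N}\|$. Expectations below refer to independent $x_1,\dots,x_N$ with the density $\rho=|u|^2$, which is bounded and H\"older continuous.

\smallskip
{\bf Step 1.} We claim that $\sup_{x_1}\E[J^p\mid x_1]\le C$ for some $p>2$. Let $a=\frac p2\max(-\ga_N,0)$. Since $\ga>-1$, we can choose $p>2$ so that $a$ stays below a constant smaller than $1$. As in \cite{CLMP}, we decouple the pairs, here by the inequality between the geometric and arithmetic means:
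$$
J^p\le\prod_{i=1}^N\Bigl(\prod_{j\ne i}e^{av(x_i-x_j)}\Bigr)^{1/N}\le\frac1N\sum_{i=1}^N\prod_{j\ne i}e^{av(x_i-x_j)}.
$$
We have $\sup_x\int e^{av(x-y)}\rho(y)\,dy\le1+C/N$. In the $i$th term, integrate first over the $x_j$ with $j\notin\{1,i\}$, and then over $x_i$ if $i\neq1$. This gives the bound $(1+C/N)^{N-1}$.

\smallskip
{\bf Step 2.} Both $\int v$ and $\int v^2$ are $O(1/N)$. Hence $\theta\,\E V=O(1)$. Only pairs of terms with a common index contribute to the variance, so
$$
\mathrm{Var}(\theta V)\le C\theta^2\bigl(N^2\cdot N^{-1}+N^3\cdot N^{-2}\bigr)\to0.
$$
With Step 1 this gives $\E(J-c_N)^2\to0$, where the constants $c_N=e^{-\theta\E V}$ are bounded away from $0$ and $\infty$. Therefore $\|\Psi_N-u^{\otimes N}\|\to0$.

\smallskip
{\bf Step 3.} The function
$$
\Phi=W_N^{-1/2}Ju^{\otimes N}=u^{\otimes N}\prod_{i<j}\max\bigl(|e^{\ii x_i}-e^{\ii x_j}|,\,1/N\bigr)^{-\theta}
$$
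belongs to the domain of the form \eqref{eq_energyN}. Indeed, at fixed $N$ one can mollify the Lipschitz product and approximate $u$ in $H^1$ by smooth functions, using that the one-variable marginals of $W_N$ are constant. Further,
$$
W_N^{1/2}\pa_1\Phi=J\,\bigl(u'(x_1)-b\,u(x_1)\bigr)\prod_{j\ge2}u(x_j),\qquad b=\frac\theta2\sum_{j\ge2}\cot\tfrac{x_1-x_j}2\ \mathbf 1_{\{|e^{\ii x_1}-e^{\ii x_j}|>1/N\}}.
$$
Given $x_1$, the summands of $b$ are independent and bounded by $|\ga_N|$. Their second moments are $O(\theta^2N)=O(1/N)$. Their means are $O(1/N)$, because the cotangent is odd and $\rho$ is H\"older continuous. Hence $\E[e^{\pm b}\mid x_1]\le C$. H\"older's inequality and Step 1 give $\E[J^2(1+b^2)\mid x_1]\le C$. So $\|\pa_1\Phi\|\le C$, and the energy is bounded by \eqref{eq_energyN}.
\end{proof}

\subsection{Uniqueness and the limiting density}\label{sec_unique}

Let $u_t$ and $\tilde u_t$ be two solutions with the same initial value. Case (b) applies to both, so they differ by a time-dependent phase. They then solve the same linear equation \eqref{eq_linear} below, and inner products of solutions of that equation are constant. Thus $\la u_t,\tilde u_t\ra=1$, that is, $u_t=\tilde u_t$. This completes the proof of Theorem \ref{thm_main}.

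\begin{corollary}\label{cor_density}
In the setting of Theorem \ref{thm_main}, sample $(x_1,\dots,x_N)$ with density $|\Psi_N(t)|^2$. Then for each $k\ge1$, in probability,
$$
\frac1N\sum_{j=1}^Ne^{\ii kx_j}\longrightarrow\int e^{\ii kx}|u_t(x)|^2dx=\Bigl\la u_0,\Bigl(Z\,e^{\ii t(2L_{u_0}+\ga P_{u_0}+1)}\Bigr)^ku_0\Bigr\ra.
$$
\end{corollary}
\begin{proof}
The convergence of $\Gamma^{(1)}$ and $\Gamma^{(2)}$ shows that the mean converges and the variance vanishes. The equality is Theorem \ref{thm_words} with $A=Z^k$.
\end{proof}

\section{Law of Large Numbers for wave functions}\label{sec_LLN}

This section is devoted to Theorem \ref{thm_LLN}. We fix $u$ and put $\rho=|u|^2\in H^1(\T)$. For $x,y\in\T$, we let $[x,y]$ be the shorter arc between them and $|x-y|$ its length.

\subsection{The weight seen by one particle}

Let $\ell(x)=\log|1-e^{\ii x}|=-\sum_{m\ne0}\frac{e^{\ii mx}}{2|m|}$.

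\begin{lemma}\label{lem_weight}
Let probability measures $\nu_n$ on $\T$ converge weakly to a measure $\nu$ without atoms, and let $a_n\to a$ in $\R$. Then $\exp(a_n\,\ell*\nu_n)\to\exp(a\,\ell*\nu)$ in $L^p(\T)$ for every $p<\infty$.
\end{lemma}
\begin{proof}
By dominated convergence for the Fourier coefficients, $\ell*\nu_n\to\ell*\nu$ in $L^2$. So the exponentials converge in measure, and it suffices to bound them in every $L^p$. Replacing $a_n$ by $pa_n$, we may take $p=1$.

Cover $\T$ by finitely many arcs $I$ so short that the concentric arcs $I'$ of triple length satisfy $|a_n|\nu_n(I')\le1/2$ for large $n$. For $x\in I$, the part of $\nu_n$ outside $I'$ contributes a bounded factor. If $\nu_n(I')>0$, then Jensen's inequality bounds the remaining factor by
$$
\frac1{\nu_n(I')}\int_{I'}e^{|\ell(x-y)|/2}\,\nu_n(dy).
$$
The integral of this expression over $x$ is at most $\int e^{|\ell|/2}<\infty$.
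\end{proof}

For a finite configuration $X$ of points of $\T$ with empirical measure $\nu_X$, set
$$
d(X)=\sum_{m\ge1}2^{-m}|\hat\nu_X(m)-\hat\rho(m)|^2,\qquad w_X(x)=\prod_{y\in X}|e^{\ii x}-e^{\ii y}|^{2\theta}.
$$
We use configurations of $N$, $N-1$ or $N-2$ points. On them $d$ is smooth, its first partial derivatives are $O(1/N)$, and adding or removing a point changes it by $O(1/N)$. A sequence of sets of configurations is \emph{localized} if the supremum of $d$ over them tends to $0$. A sequence of functions is localized if their supports are.

Define $w=\exp(2\ga\,\ell*\rho)$. Since $D(\ell*\rho)=-\frac12S\rho\in H^1$, this is a positive $C^1$ function, and
\begin{equation}\label{eq_conj}
w^{1/2}D(w^{-1/2}f)=Df+\tfrac\ga2(S\rho)f.
\end{equation}
By Lemma \ref{lem_weight}, for all $s\in\R$ and $p<\infty$ we have $w_X^s\to w^s$ in $L^p$, uniformly over localized sets of $X$. For such $X$ and smooth $g$, we have $\int_{[x,y]}w_X^{-1}\le C|x-y|^{3/4}$, and the Cauchy--Schwarz inequality yields
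\begin{equation}\label{eq_Sobolev}
|g(x)-g(y)|^2\le C|x-y|^{3/4}\int_{[x,y]}|g'|^2w_X,\qquad \sup|g|^2\le C\int(|g|^2+|g'|^2)\,w_X.
\end{equation}

\begin{lemma}\label{lem_reduce}
In proving either implication of Theorem \ref{thm_LLN}, we may assume that $\Phi_N$ is smooth and localized.
\end{lemma}
\begin{proof}
Both properties in the theorem are stable under perturbations of $\Phi_N$ whose norms tend to $0$. Trigonometric polynomials form a core, so we may assume that $\Phi_N$ is smooth.

Either property implies that $\delta_N:=\int d\,|\Psi_N|^2\to0$. For condensation, this follows from the convergence of $\Gamma^{(1)}$ and $\Gamma^{(2)}$. For the LLN, take $A=PZ^{-m}-\hat\rho(m)$. Then $A^N\Phi_N=(\hat\nu_X(m)-\hat\rho(m))\Phi_N$, where $X=(x_1,\dots,x_N)$, while $A^uu=0$.

Let $\eps_N=\max(\delta_N^{1/2},N^{-1/2})$. Multiply $\Phi_N$ by $\zeta(d/\eps_N)$, where $0\le\zeta\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. By Markov's inequality this changes $\Phi_N$ by $o(1)$ in norm. The derivatives of the cutoff are $O(N^{-1/2})$, so the energy stays bounded. It remains to normalize.
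\end{proof}

From now on $\Phi_N$ is smooth, localized, and satisfies $\|\pa_1\Phi_N\|\le C$. We separate the first variable from $X=(x_2,\dots,x_N)$. Let $\G_N=L^2(\T^{N-1},W_{N-1})$, where $W_{N-1}$ has the same $\theta$ as $W_N$. Then $W_N(x_1,X)=w_X(x_1)W_{N-1}(X)$, and $F\mapsto w_X^{1/2}F$ is an isometry from $\K_N$ to $L^2(\T)\otimes\G_N$. The matrix $\Gamma^{(1)}_{\Psi_N}$ is the partial trace over $\G_N$ of the projection onto $w_X^{1/2}\Phi_N$.

If $F_N\in\K_N$ is localized and $\int\sup_{x_1}|F_N(x_1,X)|^2\,W_{N-1}(X)\,dX\le C$, then the uniform convergence $w_X^{1/2}\to w^{1/2}$ in $L^2$ gives
\begin{equation}\label{eq_freeze}
\bigl\|w_X^{1/2}F_N-w^{1/2}F_N\bigr\|_{L^2(\T)\otimes\G_N}\to0.
\end{equation}
By \eqref{eq_Sobolev}, this applies to $\Phi_N$.

\begin{df}
A sequence $\chi_N\in\G_N$ is \emph{admissible} if it is localized, its terms are smooth and symmetric, and $\|\chi_N\|+\|\pa_2\chi_N\|\le C$. For a continuous function $f$ on $\T$, set
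$$
(f\odot\chi_N)(x_1,X)=f(x_1)\,w(x_1)^{-1/2}\chi_N(X),\qquad \chi_N^f(X)=\int\overline{f(x)}\,w(x)^{1/2}\Phi_N(x,X)\,dx.
$$
\end{df}

The sequence $\chi_N^f$ is admissible. Indeed, on its support $|\pa_2\chi^f_N|^2\le C\int w_X^{-1}\cdot\int|\pa_2\Phi_N|^2w_X$, and the same holds without $\pa_2$. The relation \eqref{eq_freeze} applies to $f\odot\chi_N$ for every admissible $\chi_N$. Hence
\begin{equation}\label{eq_products}
\begin{gathered}
\|f\odot\chi_N\|=\|f\|\,\|\chi_N\|+o(1),\qquad \la f\odot\chi_N,\Phi_N\ra=\la\chi_N,\chi_N^f\ra+o(1),\\
\|\chi_N^f\|^2=\la f,\Gamma^{(1)}_{\Psi_N}f\ra+o(1).
\end{gathered}
\end{equation}

\subsection{The asymptotic form of the Dunkl operator}

We approximate $\sigma$ by the odd trigonometric polynomials
$$
\sigma_n(x)=\sigma(x)\bigl(1-\cos^{2n}(x/2)\bigr).
$$
Their Fourier coefficients are $\hat\sigma_n(m)=\sgn m-\E\sgn(m-B_n)$, where $B_n+n$ is binomial with parameters $2n$ and $1/2$. These numbers are real, uniformly bounded, and tend to $\sgn m$. So the operators $S_n$ of convolution with $\sigma_n$ converge strongly to $S$ in $L^2(\T)$.

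The smoothed exchange term belongs to $\mathcal A$. Indeed, define the self-adjoint element
$$
Q_n=\frac12\sum_m\hat\sigma_n(m)\,Z^mPZ^{-m}.
$$
Then
\begin{equation}\label{eq_Q}
Q_n^N=\frac1{2N}\sum_{j\ge2}\sigma_n(x_1-x_j)s_{1j},\qquad Q_n^uf=\frac12\,u\,S_n(\bar uf).
\end{equation}
In particular, $\ga Q_n^u\to L_u-D$ strongly. Let $\CC=w^{1/2}C^\infty(\T)$. This space consists of $C^1$ functions and is dense in $H^1(\T)$.

\begin{thm}\label{thm_Dunkl}
For every $f\in\CC$ and every admissible $\chi_N$,
$$
\lim_{n\to\infty}\limsup_{N\to\infty}\ \bigl\|(T-\ga Q_n^N)(f\odot\chi_N)-(Df)\odot\chi_N\bigr\|=0.
$$
\end{thm}

We postpone the proof to Section \ref{sec_Dunkl_proof} and first derive both implications of Theorem \ref{thm_LLN}.

\begin{proof}[Proof of Theorem \ref{thm_LLN}]
{\bf Condensation implies the LLN.} Let $\chi_N=\chi_N^u$. By \eqref{eq_products}, $\|\chi_N\|\to1$. Hence $\iota_Nf=f\odot\chi_N$, for continuous $f$, is an embedding. Also $\la\iota_Nu,\Phi_N\ra\to1$, so $\Phi_N\tends u$. Clearly $Z^{\pm1}\tends Z^{\pm1}$.

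Next we show that $P\tends P_u$. Fix a continuous $f$, let $K=|f\ra\la u|$, and let $K_j$ denote $K$ acting on the $j$th variable in $L^2(\T^N)$. By definition, $w^{1/2}\iota_Nf=(K\otimes1)(w^{1/2}\Phi_N)$. Using \eqref{eq_freeze} on both sides, we get
$$
\bigl\|W_N^{1/2}\iota_Nf-K_1\Psi_N\bigr\|_{L^2(\T^N)}\to0.
$$
The symmetrization of $K_1\Psi_N$ is $\frac1N\sum_jK_j\Psi_N$. The operator $\tilde K=K-\la u,f\ra$ satisfies $\la u,\tilde Ku\ra=0$. Therefore
$$
\Bigl\|\frac1N\sum_j\tilde K_j\Psi_N\Bigr\|^2=\Tr\bigl[\Gamma^{(2)}_{\Psi_N}\,\tilde K^*\otimes\tilde K\bigr]+O(1/N)\to0.
$$
Thus $\|P\iota_Nf-\la u,f\ra\Phi_N\|\to0$, which proves $P\tends P_u$.

It follows that $Q_n^N\tends Q_n^u$. For $f\in\CC$ we get
$$
\iota_N(Df)+\ga Q_n^N\iota_Nf\tends Df+\ga Q_n^uf,
$$
and the right-hand side tends to $L_uf$ as $n\to\infty$. By Theorem \ref{thm_Dunkl}, $T\iota_Nf\tends L_uf$. The space $\CC$ is a core for each operator $aL_u+bP_u$. So Lemma \ref{lem_TK} gives $\psi(aT+bP)\tends\psi(aL_u+bP_u)$. Hence $A^N\tends A^u$ for all $A\in\mathcal A$, and the LLN follows from $\Phi_N\tends u$.

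\medskip
{\bf The LLN implies condensation.} We now use the embedding of Lemma \ref{lem_embed}.

\smallskip
\emph{Step 1.} Let $\mathbf 1\in H^1(\T)$ be the constant function. By Lemma \ref{lem_TK}, there are vectors $\Xi_N$ in the domain of $T$ with $\Xi_N\tends\mathbf 1$ and $T\Xi_N\tends L_u\mathbf 1$. Since $D\mathbf 1=0$, formula \eqref{eq_Q} gives
$$
\lim_{n\to\infty}\lim_{N\to\infty}\|(T-\ga Q_n^N)\Xi_N\|=\lim_{n\to\infty}\bigl\|\tfrac\ga2\,u\,(S-S_n)\bar u\bigr\|=0.
$$
Let $\chi_N$ be admissible and $f\in\CC$. The operator $T-\ga Q_n^N$ is self-adjoint and $f\odot\chi_N$ is smooth. Hence Theorem \ref{thm_Dunkl} implies $\la(Df)\odot\chi_N,\Xi_N\ra\to0$. The space $D\CC$ is dense in the space of $L^2$ functions with mean zero. By the first relation in \eqref{eq_products}, we conclude that
\begin{equation}\label{eq_meanzero}
\la g\odot\chi_N,\Xi_N\ra\to0\qquad\text{for every continuous $g$ with }\textstyle\int g=0.
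\end{equation}

\emph{Step 2.} The function $u$ is a uniform limit of trigonometric polynomials. Hence $u(x_1)\Xi_N\tends u$. Since also $\Phi_N\tends u$, we have $\|\Phi_N-u(x_1)\Xi_N\|\to0$. Let $f$ be continuous and orthogonal to $u$. Then $\bar uf$ has mean zero, and \eqref{eq_products}, \eqref{eq_meanzero} give
\begin{equation}\label{eq_orth}
\|\chi_N^f\|^2=\la f\odot\chi_N^f,\Phi_N\ra+o(1)=\la(\bar uf)\odot\chi_N^f,\Xi_N\ra+o(1)\to0.
\end{equation}

\emph{Step 3.} It remains to exclude a loss of mass to high frequencies. View $w^{1/2}\Phi_N$ as a function of $x_1$ with values in $\G_N$. By \eqref{eq_Sobolev}, it is H\"older continuous, uniformly in $N$. So its Fej\'er means converge to it uniformly in $N$. Given $\eps>0$, we can therefore choose $M$ such that the Fourier modes with $|m|>M$ carry squared norm at most $\eps$, for all large $N$.

Let $u,f_1,\dots,f_r$ be an orthonormal basis of the span of $u$ and $e^{\ii mx}$, $|m|\le M$. By \eqref{eq_freeze} and \eqref{eq_orth},
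$$
1+o(1)=\|w^{1/2}\Phi_N\|^2_{L^2(\T)\otimes\G_N}\le\|\chi_N^u\|^2+\sum_{i=1}^r\|\chi_N^{f_i}\|^2+\eps=\|\chi_N^u\|^2+\eps+o(1).
$$
By \eqref{eq_products}, this means that $\la u,\Gamma^{(1)}_{\Psi_N}u\ra\to1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_Dunkl}}\label{sec_Dunkl_proof}

Write $f=w^{1/2}h$ with $h$ smooth, so that $F:=f\odot\chi_N=h(x_1)\chi_N(X)$. Let $r_n=\sigma-\sigma_n$. By \eqref{eq_Dunkl} and \eqref{eq_Q},
$$
(T-\ga_NQ_n^N)F=D_1F-\frac\theta2\sum_{j\ge2}\sigma_n(x_1-x_j)F-R,\qquad R=\frac\theta2\sum_{j\ge2}r_n(x_1-x_j)(1-s_{1j})F.
$$

{\bf Step 1.} By \eqref{eq_conj}, $D_1F=\bigl(Df+\frac\ga2(S\rho)f\bigr)\odot\chi_N$. For fixed $n$, localization implies that $\theta\sum_j\sigma_n(x_1-x_j)-\ga(S_n\rho)(x_1)\to0$ uniformly on the support of $F$. Therefore
$$
(T-\ga Q_n^N)F-(Df)\odot\chi_N=\tfrac\ga2\bigl(f\,(S-S_n)\rho\bigr)\odot\chi_N-R+o(1).
$$
By \eqref{eq_products}, the upper limit of the norm of the first term is at most $C\|(S-S_n)\rho\|_{L^2}$. This tends to $0$ as $n\to\infty$.

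\smallskip
{\bf Step 2.} We estimate $R$, with constants independent of $n$. By symmetry in $x_2,\dots,x_N$,
$$
\|R\|\le\tfrac12|\ga_N|\,\bigl\|r_n(x_1-x_2)(1-s_{12})F\bigr\|.
$$
Write $x=x_1$, $y=x_2$ and $Y=(x_3,\dots,x_N)$. Then
$$
W_N=|e^{\ii x}-e^{\ii y}|^{2\theta}\,w_Y(x)\,w_Y(y)\,W_{N-2}(Y).
$$
Fix $Y$ and put $g=\chi_N(\,\cdot\,,Y)$. The configurations $Y$ with $g\not\equiv0$ form a localized set. For them \eqref{eq_Sobolev} holds and $\|w_Y\|_{L^4}\le C$. We have
$$
(1-s_{12})F=h(x)\bigl(g(y)-g(x)\bigr)+\bigl(h(x)-h(y)\bigr)g(x).
$$
Set $k=|g'|^2w_Y+\sup|g|^2$. Since $h$ is Lipschitz, \eqref{eq_Sobolev} gives
$$
|(1-s_{12})F|^2\le C|x-y|^{3/4}\int_{[x,y]}k,\qquad \int_\T k\le C\int_\T(|g|^2+|g'|^2)\,w_Y.
$$
Moreover, $|r_n(x-y)|^2\le C|x-y|^{-2}\cos^{4n}\frac{x-y}2$, and $|e^{\ii x}-e^{\ii y}|^{2\theta}\le C|x-y|^{-1/8}$ once $|\theta|\le1/16$. So the integral over $x,y$ of $|r_n\,(1-s_{12})F|^2\,W_N/W_{N-2}$ is at most
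$$
C\int_\T k(s)\left[\iint_{\{(x,y):\,s\in[x,y]\}}\frac{\cos^{4n}\frac{x-y}2}{|x-y|^{11/8}}\,w_Y(x)w_Y(y)\,dx\,dy\right]ds.
$$
For a given distance $r=|x-y|$, the condition $s\in[x,y]$ confines $x$ to a set of measure $O(r)$. H\"older's inequality with exponents $4$ and $4/3$ therefore bounds the bracket by $C\|w_Y\|_{L^4}^2\,\eta_n$, where
$$
\eta_n=\left(\int_0^\pi r^{-5/6}\cos^{16n/3}(r/2)\,dr\right)^{3/4}.
$$
Integrating over $Y$ against $W_{N-2}$, we obtain
$$
\|R\|^2\le C\eta_n\bigl(\|\chi_N\|^2+\|\pa_2\chi_N\|^2\bigr)\le C\eta_n.
$$
By dominated convergence $\eta_n\to0$, which finishes the proof.\qed

\section{From the equation to the evolution of words}\label{sec_words}

We now prove Theorem \ref{thm_words}. Fix a solution $u_t$ and write $L_t=L_{u_t}$, $P_t=P_{u_t}$. With $u=u_t$ and $\rho=|u|^2$, define the symmetric operator
$$
G_tf=D^2f+\ga\,u\,|D|(\bar uf)+\tfrac{\ga^2}4\rho^2f.
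$$
Multiplication by $u$ is bounded on $H^s$ for $|s|\le1$. Hence $G_t$ maps $H^s$ to $H^{s-2}$ for $s=0,1,2$. Here and below, all bounds are locally uniform in $t$. Let $\Sol$ be the space of locally bounded maps $f:\R\to H^1$, continuous in $L^2$, which solve
\begin{equation}\label{eq_linear}
\ii\,\pa_tf_t=G_tf_t.
\end{equation}
Equation \eqref{eq_NLS} says that $u\in\Sol$. Elements of $\Sol$ are locally Lipschitz in $H^{-1}$, weakly continuous in $H^1$, and continuous in $C(\T)$. For $f,g\in\Sol$, the function $\la f_t,g_t\ra$ is therefore locally Lipschitz. Its derivative vanishes almost everywhere by the symmetry of $G_t$, so it is constant.

\subsection{Commutation relations}

\begin{lemma}\label{lem_Lax}
Let $M_t=aL_t+bP_t$ with $a,b\in\R$. For almost every $t$ and all $f,g\in H^2$,
\begin{equation}\label{eq_Lax}
\ii\frac{d}{dt}\la f,M_tg\ra=\la G_tf,M_tg\ra-\la M_tf,G_tg\ra.
\end{equation}
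Moreover,
\begin{equation}\label{eq_shift}
Z^{-1}G_tZ=G_t+(2L_t+\ga P_t+1),\qquad ZG_tZ^{-1}=G_t-(2L_t-\ga P_t-1).
\end{equation}
\end{lemma}
\begin{proof}
The relations \eqref{eq_shift} follow from $Z^{\mp1}DZ^{\pm1}=D\pm1$ and $|m\pm1|-|m|=\pm\sgn m+\mathbf 1_{m=0}$.

For $P_t$, formula \eqref{eq_Lax} is immediate from $u\in\Sol$. For $L_t$, differentiate $\la\bar uf,S(\bar ug)\ra$ at a time when $\ii\pa_tu=Gu$ holds in $H^{-1}$, and substitute this equation. Both sides of \eqref{eq_Lax} then become continuous functions of $u\in H^1$. So it is enough to check the resulting algebraic identity for smooth $u$.

Identify functions with multiplication operators, and put $K=uS\bar u$ and $B=u|D|\bar u$. Let $\omega$ be the function obtained by applying $|D|$ to $\rho$. By \eqref{eq_NLS},
$$
\ii\,\pa_tL=\tfrac\ga2\bigl(-u''S\bar u+uS\bar u''\bigr)+\tfrac{\ga^2}2[\omega,K]+\tfrac{\ga^3}8[\rho^2,K].
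$$
On the other hand,
$$
[G,L]=\tfrac\ga2\bigl([D^2,K]+2[B,D]\bigr)+\tfrac{\ga^2}2\bigl([B,K]+\ii\rho\rho'\bigr)+\tfrac{\ga^3}8[\rho^2,K].
$$
The terms of order $\ga$ agree, because the Leibniz rule gives
$$
[D^2,K]=-u''S\bar u+uS\bar u''-2\ii\bigl(u'|D|\bar u+u|D|\bar u'\bigr),\qquad [B,D]=\ii\bigl(u'|D|\bar u+u|D|\bar u'\bigr).
$$
For the terms of order $\ga^2$, it suffices to prove the operator identity
$$
[\omega,S]=|D|\rho S-S\rho|D|+\ii\rho',
$$
and to multiply it by $u$ on the left and by $\bar u$ on the right. In the Fourier basis, the $(m,n)$ entries of its two sides are $\hat\rho(m-n)$ times the two sides of
$$
|m-n|(\sgn n-\sgn m)=|m|\sgn n-|n|\sgn m-(m-n).
$$
Both sides of the last equality are $0$ when $\sgn m=\sgn n$. They are $2(n-m)$ when $mn<0$, and $n-m$ when exactly one of $m,n$ vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{thm_words}}

{\bf Step 1.} Let $M_t=aL_t+bP_t$ with $a\ne0$, let $\lambda=\pm\ii$, and put $R_t=(M_t-\lambda)^{-1}$. We claim that $g_t=R_tf_t$ belongs to $\Sol$ whenever $f\in\Sol$.

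The operator $M_t-aD$ is bounded on $H^s$ for $|s|\le1$. Hence $R_t$ maps $H^s$ boundedly to $H^{s+1}$ for $s=0,1$, and by duality for $s=-1$. In particular, $g_t$ is locally bounded in $H^2$. The differences $M_t-M_s$ are $O(|t-s|)$ as operators from $H^1$ to $H^{-1}$, and they tend to $0$ as operators on $L^2$ when $t\to s$. The identity
$$
(M_t-\lambda)(g_t-g_s)=(f_t-f_s)-(M_t-M_s)g_s
$$
shows that $g$ is locally Lipschitz in $L^2$. Divide it by $t-s$ and let $t\to s$. By \eqref{eq_Lax}, for almost every time,
$$
(M-\lambda)\,\ii\pa_tg=G(M-\lambda)g-(GM-MG)g=(M-\lambda)Gg\qquad\text{in }H^{-1}.
$$
Since $M-\lambda$ is injective from $L^2$ to $H^{-1}$, the claim follows.

\smallskip
{\bf Step 2.} Let $\mathcal N$ be the closure in $L^2$ of $\{f_0:f\in\Sol\}$. The maps $f_0\mapsto f_t$ extend to isometries $U_t:\mathcal N\to L^2$, and $U_tu_0=u_t$. By Step 1, $\mathcal N$ is invariant under $(M_0\pm\ii)^{-1}$, and $U_t$ intertwines these operators with $(M_t\pm\ii)^{-1}$. Consequently, for every bounded continuous $\psi$, the space $\mathcal N$ is invariant under $\psi(M_0)$ and
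\begin{equation}\label{eq_inter1}
\psi(M_t)\,U_t=U_t\,\psi(M_0).
\end{equation}
The same is true for $a=0$, since $P_tU_tf=\la u_0,f\ra u_t=U_tP_0f$.

For $a\ne0$ the operator $M_0$ has compact resolvent, so $\mathcal N$ has an orthonormal basis of its eigenvectors. If $f_0$ is one of them, then $f_t=U_tf_0$ is an eigenvector of $M_t$ with the same eigenvalue. Hence $f_t$ is locally bounded in $H^1$. It is a limit in $L^2$, uniform in $t$, of elements of $\Sol$, so it solves \eqref{eq_linear}. Thus $f\in\Sol$.

\smallskip
{\bf Step 3.} Apply the last paragraph to $M_t=2L_t+\ga P_t$, and let $(M_t+1)f_t=\kappa f_t$. By the first relation in \eqref{eq_shift}, $e^{-\ii\kappa t}Zf_t$ belongs to $\Sol$. Hence $Zf_0\in\mathcal N$ and $U_tZf_0=e^{-\ii\kappa t}ZU_tf_0$. By linearity and continuity, $Z\mathcal N\subset\mathcal N$ and
\begin{equation}\label{eq_inter2}
Z\,U_t=U_t\,Z\,e^{\ii t(2L_0+\ga P_0+1)}.
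\end{equation}
The same argument with $M_t=2L_t-\ga P_t$ and the second relation in \eqref{eq_shift} gives $Z^{-1}\mathcal N\subset\mathcal N$. By Lemma \ref{lem_irred}, $\mathcal N=L^2(\T)$.

Now \eqref{eq_inter1} and \eqref{eq_inter2} yield $A^{u_t}U_t=U_t(\tau_tA)^{u_0}$ for all $A\in\mathcal A$. It remains to apply both sides to $u_0$ and take the inner product with $u_t=U_tu_0$.\qed

\section{Appendix: Existence of solutions}

\begin{prop}\label{prop_exist}
Let $\ga>-1$. For every $u_0\in H^1(\T)$ with $\|u_0\|_{L^2}=1$, equation \eqref{eq_NLS} has a solution with initial value $u_0$.
\end{prop}
\begin{proof}
The Hamiltonian of \eqref{eq_NLS} is
$$
\mathcal E(u)=\|u'\|^2+\frac\ga2\la\rho,|D|\rho\ra+\frac{\ga^2}{12}\int\rho^3,\qquad\rho=|u|^2.
$$
Suppose that $\|u\|=1$. The function $\rho+S\rho$ has mean $1$ and no negative frequencies, so its cube has mean $1$. Since $S\rho$ is purely imaginary, taking real parts gives $\int\rho^3-3\int\rho|S\rho|^2=1$. Expanding the square, we find
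$$
\mathcal E(u)=\|L_uu\|^2+\ga^2/12.
$$

{\bf Step 1.} We show that unit vectors $u_n\in H^1$ with $\|L_{u_n}u_n\|\le C$ are bounded in $H^1$. It suffices to consider a subsequence along which $\rho_n=|u_n|^2$ converges weakly to a probability measure $\nu$. For a smooth real function $f$,
$$
2\,\Im\la fu_n,L_{u_n}u_n\ra=\int f'\rho_n+\frac\ga2\iint\bigl(f(x)-f(y)\bigr)\cot\tfrac{x-y}2\,\rho_n(x)\rho_n(y)\,dx\,dy.
$$
The kernel is continuous, with the value $2f'(x)$ on the diagonal. So the right-hand side, with $\nu$ in place of $\rho_n$, is bounded by $2C\sup|f|$. Take $f(x)=\eps\zeta((x-x_0)/\eps)$, where $\zeta$ is smooth with compact support and $\zeta'(0)=1$, and let $\eps\to0$. By dominated convergence, $m=\nu(\{x_0\})$ satisfies $m+\ga m^2=0$. Since $0\le m\le1$ and $\ga>-1$, we get $m=0$.

Thus $\nu$ has no atoms. By Lemma \ref{lem_weight}, the functions $w_n=\exp(2\ga\,\ell*\rho_n)$ and $w_n^{-1}$ are bounded in every $L^p$. Put $h_n=w_n^{-1/2}u_n$. By \eqref{eq_conj},
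$$
\int(|h_n|^2+|h_n'|^2)\,w_n=1+\|L_{u_n}u_n\|^2.
$$
As in \eqref{eq_Sobolev}, the functions $h_n$ are uniformly bounded. Hence $u_n$ and $\rho_n$ are bounded in $L^4$, and so is $S\rho_n$ by the theorem of M.~Riesz. Therefore $Du_n=L_{u_n}u_n-\frac\ga2(S\rho_n)u_n$ is bounded in $L^2$.

\smallskip
{\bf Step 2.} Project the right-hand side of \eqref{eq_NLS} onto trigonometric polynomials of degree at most $M$, and start from the normalized projection of $u_0$. This ordinary differential equation conserves the $L^2$ norm and $\mathcal E$. By Step 1, its solutions are bounded in $H^1$ uniformly in $M$ and $t$. Hence they are also uniformly Lipschitz in $H^{-1}$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C(\T)$, locally uniformly in $t$, and weakly in $H^1$ for each $t$. Along it $|D|\rho$ converges weakly in $L^2$. So the limit solves \eqref{eq_NLS}.
\end{proof}

\end{document}
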